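# Mean convex neighborhoods and well-posedness through cylindrical singularities in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the mean convex neighborhood theorem of Bamler and Lai, and the uniqueness theorem that follows from it, to mean curvature flows of arbitrary codimension. Near a multiplicity-one cylindrical singularity, an $n$-dimensional flow in $\mathbb R^N$ consists of the level sets of a $C^{1,1}$ function on a fixed $(n+1)$-dimensional graph, which is $C^{1,\alpha}$ for every $\alpha<1$. A compact flow with only such singularities is unique, its level set flow does not fatten, and it satisfies a stability estimate with optimal exponents. Moreover, its regular part depends smoothly on the initial data, even after degenerate or non-isolated singularities. This last statement appears to be new for hypersurfaces as well.

## 1. Introduction

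### 1.1. Overview

A tangent flow describes a singularity from a single center. To decide whether the evolution continues uniquely, one needs a description of an entire spacetime neighborhood. For cylindrical singularities of hypersurfaces, Bamler and Lai [BL1, BL2] obtained such a description. They classified the ancient asymptotically cylindrical flows and deduced the Mean Convex Neighborhood Conjecture, whose neck case had been settled in [CHH, CHHW]. By a theorem of Hershkovits and White [HW], uniqueness through these singularities follows. Later work includes a free boundary version [BH], a shorter proof of part of the classification [CH], Morse resolutions [BSW] and generic finiteness of the singular set [DHS].

Less is known in higher codimension. Colding and Minicozzi proved that cylindrical tangent flows are unique [CM5] and that asymptotically cylindrical ancient flows are hypersurfaces in a subspace [CM4]. So the classification carries over, as noted in [CHHW, BL2]. Its applications meet two obstacles. First, a flow that has a cylindrical singularity need not lie in an $(n+1)$-plane, so there is no given manifold on which to define an arrival time. Second, the uniqueness proof traps a competitor between time translates of the flow. In higher codimension these enclose nothing, and disjoint flows can collide.

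In this paper we overcome both obstacles, using the classification of Bamler and Lai as an input. The argument that replaces the avoidance principle is quantitative, and it also yields smooth dependence on the initial data.

### 1.2. Statement of main results I: Mean convex neighborhoods

Fix $1\le n<N$. A **flow** is an $n$-dimensional, unit-regular, integral Brakke flow in $\mathbb R^N$. We write $\mathcal M$ both for a flow and for its spacetime support, and $M_t$ for the time-slices. For $0\le k<n$ let $\mathcal C^k$ be the multiplicity-one flow
$$t\mapsto\mathbb R^k\times S^{n-k}\big(\sqrt{-2(n-k)t}\big)\subset\mathbb R^{n+1}\subset\mathbb R^N .$$
A singular point is **$k$-cylindrical** if one of its tangent flows is a rotation of $\mathcal C^k$. Spheres are included as the case $k=0$. A **model of type $k$** is a flow, defined for all times, that lies in an affine $(n+1)$-plane and whose blow-down is a rotation of $\mathcal C^k$. By [BL2], the models are the shrinking spheres, ancient ovals, bowls and flying wings, possibly times a Euclidean factor.

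Where $\mathbf H\ne0$, we set $\nu=\mathbf H/|\mathbf H|$ and denote by $\hat A$ the part of the second fundamental form orthogonal to $\nu$.

**Theorem 1.1.** *Let $X_0$ be a $k$-cylindrical point of a flow $\mathcal M$ defined over an open time-interval. After a rigid motion, a neighborhood of $X_0$ in $\mathcal M$ has the form*
$$\{(y,f(y),u(y)):y\in B\}\subset\mathbb R^{n+1}\times\mathbb R^{N-n-1}\times\mathbb R$$
*for a ball $B\subset\mathbb R^{n+1}$, and the following holds.*

*(a) $f\in C^{1,\alpha}(B)$ for every $\alpha<1$, and $u\in C^{1,1}(B)$.*

*(b) The regular points are those with $Du\ne0$. At these points, viewing $u$ as a function on $\Sigma=\operatorname{graph}f$, we have*
$$\mathbf H=\frac{\nabla^\Sigma u}{|\nabla^\Sigma u|^2}\neq0,\qquad|\hat A|+|\nabla^\perp\nu|\le C_\varepsilon|\mathbf H|^\varepsilon\quad\text{for every }\varepsilon>0 .$$

*(c) Every singular point in this neighborhood is $l$-cylindrical for some $l\le k$. Every blow-up limit along points converging to $X_0$ is empty, a static multiplicity-one plane, or a model of type at most $k$.*

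For $N=n+1$ this recovers [BL2, Theorems 1.11 and 1.12]. For mean convex hypersurfaces the regularity of $u$ is due to [CM2], and $u$ need not be $C^2$ [CM3]. The estimate in (b) may be compared with Naff's planarity estimate [N] (see also [L]). That result bounds $|\hat A|$ by $C|\mathbf H|^{1-\sigma}$ for some $\sigma>0$, under a global pinching assumption instead of an assumption on a tangent flow.

### 1.3. Statement of main results II: Well-posedness

For an $n$-plane $P$ and a smooth function $F(x,t)$, set $\Box_PF=\partial_tF-\operatorname{tr}_PD^2F$. A closed set $\mathcal N\subset\mathbb R^N\times I$ is a **weak set flow** if it has the following property. Whenever $t_0>\inf I$ and $F|_{\mathcal N\cap\{t\le t_0\}}$ has a local maximum at $(x_0,t_0)$, there is an $n$-plane $P\perp DF$ with $\Box_PF\ge0$ at that point. Examples are the support of any integral Brakke flow and the level set flow of Ambrosio and Soner [AS].

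Let $\|(x,t)\|=\max\{|x|,|t|^{1/2}\}$, and let $\mathcal B(X,r)$ denote the open balls of the associated metric. Given a flow $\mathcal M$ and any spacetime point $Y$, let $d(Y)$ be the distance from $Y$ to $\mathcal M$ in this metric. Define the **regularity scale** by
$$\rho(Y)=\sup\{r:\ \mathcal M\cap\mathcal B(Y,r)\text{ is regular and satisfies }|A|\le r^{-1}\}.$$
It is $1$-Lipschitz, it vanishes exactly on the singular set, and $d\le\rho$. A flow on $[0,\infty)$ **starts from** a closed embedded submanifold $M_0$ if it agrees with the classical solution for a short time.

**Theorem 1.2.** *Let $\mathcal M$ start from $M_0$, and suppose that its singular points with $t\le T$ are cylindrical. Then there is a constant $C$ with the following property. If $\eta\in[0,1]$ and $\mathcal N$ is a weak set flow on $[0,T]$ whose initial slice lies within distance $\eta$ of $M_0$, then*
$$d\,\rho\le C\eta\qquad\text{on }\mathcal N .$$
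*In particular, $d\le C\sqrt\eta$ on $\mathcal N$.*

Concentric spheres of radii $1$ and $1+\eta$ show that both bounds are optimal. For hypersurfaces, related estimates are obtained from time translates in [Sz, DHS].

**Corollary 1.3.** *In this setting the following holds for some $T'>T$.*

*(a) On $[0,T']$, the level set flow of $M_0$ is the support of $\mathcal M$, and every flow starting from $M_0$ equals $\mathcal M$.*

*(b) If $M_0^i\to M_0$ smoothly, then any flows starting from $M^i_0$ converge to $\mathcal M$ on $[0,T']$. For large $i$, their singular points with $t\le T'$ are cylindrical.*

Part (a) is the counterpart of [BL2, Corollary 1.16] in arbitrary codimension.

**Theorem 1.4.** *In the same setting, let $M_0^s$ be a smooth one-parameter family with $M_0^0=M_0$, and let $\mathcal M^s$ start from $M^s_0$. Near each regular point of $\mathcal M$ with $t\le T$, and for small $|s|$, the flows $\mathcal M^s$ are graphs of a function that is jointly smooth in space, time and $s$. In particular, if $T$ is a regular time, then $s\mapsto M^s_T$ is a smooth family near $s=0$.*

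The closest earlier work that I know is [DHS], where perturbations of a hypersurface flow are followed past nondegenerate singularities.

### 1.4. Structure of the paper and overview of the proof

Section 2 collects background. In Section 3 we show that, near a cylindrical point, the deviation of the flow from an $(n+1)$-plane decays almost quadratically with the scale. The idea of detecting codimension through caloric functions on the cylinder is from [CM4]. The counting of scales is from [CHN].

In Section 4 we prove that an ancient weak set flow that approaches a model fast enough is contained in it. The tool is an explicit barrier built from the arrival time. Section 5 transplants this barrier to the given flow. It also provides a supersolution comparable to $1/\rho$, which rests on Section 3 and gives the optimal exponent.

Theorem 1.1 is proved in Section 6 and the remaining results in Section 7. There we maximize a weighted distance between the two flows. If the distance at the maximum is comparable to $\rho$, Section 4 gives a contradiction. Otherwise the barriers do. This use of weights and of a semi-local maximum principle is modeled on the work of Bamler and Kleiner on Ricci flow [BK].

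## 2. Preliminaries

### 2.1. Flows and their limits

We write $\mathcal M_{X,r}$ for the flow translated by $-X$ and parabolically rescaled by $r^{-1}$. We use the standard theory [I, E, W2, SW] freely. Flows with local mass bounds subconverge to a flow. The supports then converge locally in the Hausdorff sense, and the convergence is smooth near regular points of the limit. If all singular points of the limit are cylindrical, then $\rho$ converges as well, because the curvature is unbounded near such points. For static planes and the empty flow, $\rho=\infty$.

Fix a metric that induces vague convergence of Radon measures on $\mathbb R^N\times(-4,0)$. Let $e_k(\mathcal M)$ be the distance from the spacetime measure of $\mathcal M$ to the set of rotations of $\mathcal C^k$. This quantity is continuous under convergence of flows. If the $\mathcal M_i$ are defined on $(-4,4)$ and $e_k(\mathcal M_i)\to0$, then a subsequence converges on all of $(-4,4)$ to a rotation of $\mathcal C^k$, since the limit has no mass left at time $0$.

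On a smooth flow, $\Box_{TM}F=(\partial_t-\Delta)F$, where on the right $\partial_t$ is the normal time derivative. We set
$$\mathcal L=\partial_t-\Delta-|A|^2 .$$
Every $\Box_P$ annihilates affine functions of $x$ and the function $|x|^2+2nt$. We identify planes with orthogonal projections.

### 2.2. Models

**Theorem 2.1 (Bamler–Lai).**

*(a) A model of type $k$ is convex and has positive mean curvature $H$ at regular points. Either it is a smooth translator, and we set $T_*=\infty$, or it is the product of $\mathbb R^l$, $l\le k$, with a compact flow that shrinks to a round point at a time $T_*$. Here $l=k$ only for the cylinder. The curvature is bounded on $(-\infty,t]$ for each $t<T_*$.*

*(b) Every sequence of models subconverges to a model, a static multiplicity-one plane or the empty flow.*

*(c) Consider an ancient flow in $\mathbb R^{n+1}$. Suppose that for all $t\ll0$ the slice $|t|^{-1/2}M_t$ is sufficiently close, smoothly on a large ball, to some rotation of the time $-1$ slice of $\mathcal C^k$. Then its blow-down is a rotation of $\mathcal C^k$.*

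For (a) and (b) see [BL2, Theorems 1.2–1.4 and 1.10]. Part (c) goes back to [CIM, CM1]. It is proved in [BL1] and used in this form in the proof of [BL2, Lemma 7.1].

By (a), a model in $\mathbb R^{n+1}$ is the graph $\{t=u(x)\}$ of a continuous function on all of $\mathbb R^{n+1}$. At regular points, $q:=|Du|=1/H$. Normalizing $\rho=1$ at such a point and using (b), we obtain
$$c\rho\le q\le C\rho,\qquad|D^2u|\le C,\qquad|D^3u|\le C/q .\tag{2.1}$$
The singular set is empty or an affine subspace of codimension at least two. Hence $Du$ is globally Lipschitz.

### 2.3. Weak set flows

**Lemma 2.2.** *Supports of integral Brakke flows, level set flows, and local Hausdorff limits of weak set flows are weak set flows. Every weak set flow $\mathcal N$ has the following properties.*

*(a) Suppose that $\Box_PF\le0$ for all $P$. Then the maximum of $F$ on $\mathcal N\cap(\bar B_L\times[t_1,t_2])$ is attained on the parabolic boundary. If $F$ is bounded above on $\mathcal N\cap\{t_1\le t\le t_2\}$, then its supremum there equals its supremum at time $t_1$.*

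*(b) If $(x_0,t_0)\in\mathcal N$ and $t_1<t_0$, then $x_0$ lies within distance $\sqrt{2n(t_0-t_1)}$ of the slice at time $t_1$.*

*(c) If $\mathcal N$ lies in a subspace of $\mathbb R^N$, then it is a weak set flow in that subspace.*

*Proof.* Suppose that $F$ violates the definition at the point $0$ in the support of a Brakke flow, with $F(0)=0$. For large $\Lambda$, the function $\tilde F=F+\Lambda F^2-|x|^4-t^2$ satisfies $\Box_P\tilde F<0$ near $0$ for all $P$. For small $\varepsilon$, the function $\varphi=(\tilde F+\varepsilon)_+^3$ vanishes on the support near the parabolic boundary of a small backward cylinder. Brakke's inequality gives $\frac d{dt}\int\varphi\le\int\Box_{TM}\varphi\le0$. So there is no mass in a backward neighborhood of $0$, although the Gaussian density at $0$ is at least $1$.

The level set flow is the zero set of a viscosity solution $U\ge0$. Here one makes the maximum strict, applies the supersolution property of $jU$ at maxima of $F-jU$, and lets $j\to\infty$. For a limit of sets $\mathcal N_i$, make the maximum strict, choose $(x_i,t_i)\in\mathcal N_i$ converging to it, and maximize $F$ locally on $\mathcal N_i\cap\{t\le t_i\}$.

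For (a), subtract $\varepsilon(|x|^2+(2n+1)t)$. For (b), apply (a) to $-|x-x_0|^2-2nt$. For (c), add $\Lambda$ times the squared distance to the subspace and let $\Lambda\to\infty$. ∎

## 3. Decay of non-planarity

### 3.1. Statement of the main result

Define
$$\beta(X,r)=r^{-1}\min_V\,\sup\{\operatorname{dist}(x,V):(x,t)\in\mathcal M\cap\mathcal B(X,r)\}\le1,$$
where $V$ ranges over affine $(n+1)$-planes. Let $V(X,r)$ be a minimizer.

**Proposition 3.1.** *Let $\mathcal M_i\to\mathcal M$ and $X_i\to X_0$, where $X_0$ is a $k$-cylindrical point of $\mathcal M$ at an interior time. Let $r_i\to0$ be positive and $\alpha\in(0,1)$. Below, quantities at $X_i$ refer to $\mathcal M_i$.*

*(a) A subsequence of $(\mathcal M_i)_{X_i,r_i}$ converges to a model of type at most $k$, a static multiplicity-one plane or the empty flow.*

*(b) If $X_i$ is singular and $i$ is large, then each tangent flow at $X_i$ is a rotation of some $\mathcal C^l$ with $l\le k$.*

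*(c) If $X_i\in\mathcal M_i$ and $\rho(X_i)\le r_i$, then $r_i^{-\alpha}\beta(X_i,r_i)$ is bounded.*

*(d) If the $X_i\in\mathcal M_i$ are regular, then there are $c,C>0$ such that for large $i$ we have $|\mathbf H|\ge c/\rho$ and $|\hat A|+|\nabla^\perp\nu|\le C\rho^{\alpha-1}$ at $X_i$.*

### 3.2. Decay near a cylinder

**Lemma 3.2.** *Let $h$ solve the heat equation on $\mathcal C^k\cap\mathcal B(0,1)\cap\{t<0\}$, with $|h|\le1$. Then $|h-\ell|\le C\|X\|^2$ for an affine function $\ell$ on $\mathbb R^{n+1}$ whose coefficients are bounded by $C=C(n)$.*

*Proof.* It suffices to prove the bound near the origin. Set $m=n-k$, use coordinates $(y,v)\in\mathbb R^k\times\mathbb R^{m+1}$, and work on $\{|y|\le\frac12,\ -\frac1{8n}\le t<0\}$. The equation is
$$\partial_th=\Delta_yh+\tfrac1{2m|t|}\Delta_{S^m}h .$$
Split $h=h_0+h_1+h_2$ into spherical harmonics of degree $0$, $1$ and at least $2$.

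The function $h_0(y,t)$ is a bounded solution of the Euclidean heat equation. So it is affine in $y$ up to $O(\|X\|^2)$.

Next, $h_1=v\cdot g(y,t)$, where $g$ solves the Euclidean heat equation and $|g|\le C|t|^{-1/2}$. This bound is integrable, so interior estimates bound $g$ and its derivatives up to $t=0$. Hence $h_1=v\cdot g(0,0)+O(\|X\|^2)$.

Finally, $\psi=\int_{S^m}h_2^2$ satisfies
$$\partial_t\psi\le\Delta_y\psi-(2+\tfrac2m)|t|^{-1}\psi .$$
Let $p=|y|^2+m(2k+4)|t|$. Then $\Delta_yp^2\le(4k+8)p$, so $p^2$ is a supersolution of this inequality. The maximum principle gives $\psi\le Cp^2$. Interior estimates at scale $|t|^{1/2}$ now give $|h_2|\le C\|X\|^2$. ∎

**Lemma 3.3.** *There is a $C_0(n,N)$ such that for every $\theta\in(0,\frac12)$ there is a $\delta>0$ with the following property. If $\mathcal M$ is defined on $(-4,4)$ and $e_k(\mathcal M)\le\delta$, then $\beta(0,\theta)\le C_0\theta\,\beta(0,1)$.*

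*Proof.* It suffices to consider flows $\mathcal M_i\to\mathcal C^k$ with $\varepsilon_i:=\beta(0,1)>0$, and to prove the bound along a subsequence. The optimal planes converge to $\mathbb R^{n+1}$. After small rotations they have the form $\{z=z_i\}$, where $z$ denotes the last $N-n-1$ coordinates.

Let $h_i$ be a component of $(z-z_i)/\varepsilon_i$. It is affine, and $|h_i|\le1$ on $\mathcal M_i\cap\mathcal B(0,1)$. For $t<0$, its restrictions to $\mathcal M_i$ subconverge smoothly to a function $h$ as in Lemma 3.2. So for large $i$,
$$|h_i-\ell|\le C\big(|x|^2+2n(t+2\theta^2)\big)$$
at all points of $\mathcal M_i$ in the parabolic boundary of $\bar B_{1/2}\times[-\theta^2,\theta^2]$. On the lateral boundary this uses only that $h_i$ and $\ell$ are bounded. By Lemma 2.2(a), the inequality also holds inside. Thus $|h_i-\ell|\le C\theta^2$ on $\mathcal M_i\cap\mathcal B(0,\theta)$, which proves the lemma. ∎

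**Lemma 3.4.** *There is a $\delta_0>0$ with the following property. If $\mathcal M$ is defined for all times and $e_k(\mathcal M_{0,r})\le\delta_0$ for all $r\ge1$, then $\mathcal M$ is a model of type $k$.*

*Proof.* Choose $\theta$ with $C_0\theta\le\frac12$. Then $\beta(0,r)\le2^{-j}\beta(0,\theta^{-j}r)\le2^{-j}$ for all $r\ge1$ and all $j$. So $\mathcal M$ lies in an $(n+1)$-plane. For small $\delta_0$, local regularity allows us to apply Theorem 2.1(c). ∎

### 3.3. Proof of Proposition 3.1

*(a)* Given Lemma 3.4, we can follow the proof of [BL2, Lemma 7.1]. By a diagonal argument, the flows $\mathcal M_i'=(\mathcal M_i)_{X_i,r_i}$ satisfy $e_k((\mathcal M'_i)_{0,R_i})\to0$ for some $R_i\to\infty$. We show by induction on $k$ that this property implies the conclusion. The localized monotonicity formula provides the area bounds needed for all limits below.

Let $s_i\in[1,R_i]$ be minimal such that $e_k((\mathcal M'_i)_{0,r})\le\delta_0$ for all $r\in[s_i,R_i]$. Then $s_i/R_i\to0$. By Lemma 3.4, the flows $(\mathcal M'_i)_{0,s_i}$ subconverge to a model $\mathcal M'$ of type $k$. If $s_i$ is bounded, we are done.

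Otherwise we may assume $s_i\to\infty$, and then $e_k(\mathcal M')=\delta_0$. If the origin is not a singular point of $\mathcal M'$, then $\mathcal M'_i$ subconverges to a plane or the empty flow. If it is singular, then $\mathcal M'$ is not a cylinder, since $e_k(\mathcal M')\ne0$. So the origin is $l$-cylindrical with $l<k$, by Theorem 2.1(a). Hence $e_l((\mathcal M_i')_{0,R'_i})\to0$ for some $R_i'\to\infty$, and the induction hypothesis applies.

*(b)* Let $\mathcal T_i$ be tangent flows at singular points $X_i$. By (a) and a diagonal argument, they subconverge to a flow that is singular at the origin, and is therefore a model of some type $l\le k$. A model that is self-similar for $t<0$ equals its blow-down. So $e_l(\mathcal T_i)\to0$. By self-similarity and Lemma 3.4, $\mathcal T_i$ is a model of type $l$ for large $i$, and hence a cylinder.

*(c)* Choose $\theta$ with $C_0\theta\le\theta^\alpha$, and choose $\delta$ as in Lemma 3.3. Call a scale $s$ *good* if $e_l((\mathcal M_i)_{X_i,s})\le\delta$ for some $l$. Let $\Theta_i(s)$ be the localized Gaussian density ratio at $X_i$. For small $s$ it is nondecreasing and uniformly bounded.

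There is an $\varepsilon>0$ such that, for $i\ge1/\varepsilon$, every positive $s\in[\rho(X_i),\varepsilon^2]$ with
$$\Theta_i(s/\varepsilon)-\Theta_i(\varepsilon s)\le\varepsilon$$
is good. Indeed, the rescaled flows in a sequence of counterexamples would subconverge to a self-similar flow with $\rho(0)\le1$. By (a), this limit is a model, and hence a cylinder.

So all but a bounded number of the scales $\theta^j\in[r_i,\varepsilon^2]$ are good. At a good scale, $\beta(X_i,\theta s)\le\theta^\alpha\beta(X_i,s)$. At any scale, $\beta(X_i,\theta s)\le\theta^{-1}\beta(X_i,s)$. Iterating proves (c).

*(d)* We have $r_i:=\rho(X_i)\to0$. After rescaling by $r_i^{-1}$, the flows subconverge smoothly near the origin to a model. This gives the lower bound on $|\mathbf H|$.

The coordinates normal to $V=V(X_i,r_i)$ solve the heat equation on the rescaled flow, and they are $O(r_i^\alpha)$ by (c). By interior estimates, so are their derivatives at the origin. Hence the values of $A$ and of the derivative of $\mathbf H$ lie within $O(r_i^\alpha)$ of the direction of $V$. Likewise, the $(n+1)$-plane $TM\oplus\mathbb R\nu$ makes an angle $O(r_i^\alpha)$ with $V$. Therefore $|\hat A|+|\nabla^\perp\nu|=O(r_i^\alpha)$, and scaling back proves (d). ∎

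## 4. Rigidity of models among weak set flows

### 4.1. Statement of the main result

**Proposition 4.1.** *Let $\mathcal M$ be a model and let $\mathcal N\subset\mathbb R^N\times(-\infty,0]$ be a weak set flow. If $d\rho^E$ is bounded on $\mathcal N$ for some $E>1$, then $\mathcal N\subset\mathcal M$.*

Time translates show that this fails for $E=1$. Compare [BL2, Proposition 4.1], which concerns two asymptotically cylindrical hypersurface flows and assumes a faster decay.

In this section $\mathcal M=\{t=u(x)\}$ lies in $\mathbb R^{n+1}$, and constants may depend on $\mathcal M$.

### 4.2. A barrier on the model

We need two consequences of the convergence of the blow-downs. First, for each $\gamma>0$,
$$\sup_{x\in\mathbb R^N}\ \frac{R}{|x|+R}\,\min\{1,\rho(x,-R^2)^{-\gamma}\}\longrightarrow0\qquad\text{as }R\to\infty .\tag{4.1}$$
Indeed, for each fixed $L$ we have $\rho(x,-R^2)\ge cR$ on $\{|x|\le LR\}$ once $R$ is large.

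Second, for each $\sigma>0$,
$$q(x)\le\sigma|x|+C_\sigma(1+|u(x)|)^{1/2}.\tag{4.2}$$
Otherwise, take a sequence of counterexamples $x_j$ and rescale by $q(x_j)^{-1}\to0$. The points $(x_j,u(x_j))$ subconverge to a point of the cylinder at time $0$. This point is singular, yet it has $\rho>0$ by (2.1).

For $R\ge1$ and $t\in[-R^2,0]$ define
$$\chi_R=\big(|x|^2+2n(t+2R^2)\big)^{1/2},\qquad G_R=\chi_R-C_1q+\Lambda R,$$
where $C_1=n(1+2\sup|Dq|)$. Note that $|D\chi_R|\le1$, $|D^2\chi_R|\le C$, and $\Box_P\chi_R\ge0$ for all $P$. By (4.2), we can fix $\Lambda$, independent of $R$, such that
$$\tfrac12|x|+R\le G_R\le|x|+CR\qquad\text{wherever }|u(x)|\le2R^2 .\tag{4.3}$$

Where $q>0$, let $P_0=(Du)^\perp\subset\mathbb R^{n+1}$ and set
$$\mathcal DG=\Box_{P_0}G+2q^{-1}\langle P_0Dq,DG\rangle .$$
Since $\mathcal LH=0$, we have $\mathcal L(HG)=H\,\mathcal DG$ on $\mathcal M$. Taking $G=q$ gives $\mathcal Dq=-|A|^2q\le-1/(nq)$. This holds for all $t$, as $q$ does not depend on time. By the choice of $C_1$,
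$$\mathcal DG_R\ge1/q,\qquad\text{and in particular}\qquad\mathcal L(HG_R)>0\ \text{ on }\mathcal M .\tag{4.4}$$

### 4.3. Proof of Proposition 4.1

Since $d\le\rho$, on $\mathcal N$ we have $d\le C\min\{1,\rho^{-E}\}$ and $d\rho\le C\min\{1,\rho^{1-E}\}$.

*Step 1: $\mathcal N$ lies in $\mathbb R^{n+1}$.* Let $z$ be a coordinate normal to $\mathbb R^{n+1}$, so that $|z|\le d$. Fix $\sigma>0$. By (4.1), for large $R$ we have $\pm z-\sigma\chi_R/R\le0$ on $\mathcal N$ at time $-R^2$. By Lemma 2.2(a), this persists. Letting $R\to\infty$ and then $\sigma\to0$ gives $z=0$ on $\mathcal N$.

Now set $w=t-u(x)$. Comparing with a nearest point of $\mathcal M$ and using (2.1), we find
$$|w|\le Cd\rho\le C\min\{1,\rho^{1-E}\}\qquad\text{on }\mathcal N .\tag{4.5}$$

*Step 2: If $q\ge q_0>0$ on $\mathcal N\cap\{t\le t_1\}$, then $w=0$ on this set.* Fix $\sigma>0$, set $b=\sigma/R$ for large $R$, and consider
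$$F=\pm w-bG_R\qquad\text{on }\mathcal N\cap\{-R^2\le t\le t_1\}.$$
Here $|u|\le2R^2$. By (4.3), $F$ attains its maximum. By (4.1) and (4.5), $F\le0$ at time $-R^2$.

Suppose that the maximum is attained at a later time. By Lemma 2.2(c), we then have $\Box_PF\ge0$ for the hyperplane $P\subset\mathbb R^{n+1}$ orthogonal to $Du\pm bDG_R$. The first two spatial derivatives of $G_R$ are bounded in terms of $q_0$. The unit normal of $P$ is
$$q^{-1}\big(Du\pm bP_0DG_R\big)+O(b^2/q).$$
We have $\operatorname{tr}_{P_0}D^2u=-1$ and $D^2u(Du,\cdot)=q\,Dq$. It follows that
$$\Box_PF=\pm(1+\operatorname{tr}_PD^2u)-b\,\Box_PG_R=-b\,\mathcal DG_R+O(b^2/q).$$
By (4.4), this is negative for large $R$, which is a contradiction. So $|w|\le\sigma G_R/R$. Let $R\to\infty$ and then $\sigma\to0$.

*Step 3: Conclusion.* If $T_*=\infty$, then $q$ is bounded below and we are done. Otherwise, let $t^*$ be the supremum of all $t_1\le0$ with $\mathcal N\cap\{t\le t_1\}\subset\mathcal M$. Since $w$ is bounded, Step 2 shows that $t^*>-\infty$. By Lemma 2.2(b), the inclusion also holds for $t_1=t^*$. Suppose that $t^*<0$.

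If $t^*<T_*$, then $M_{t^*}$ has positive distance from the singular subspace $\mathbb R^l$. By Lemma 2.2(b), the same is true for $\mathcal N$ up to a slightly later time. Step 2 then contradicts the choice of $t^*$.

If $t^*\ge T_*$, then at time $T_*$ the set $\mathcal N$ lies in $\mathbb R^l$, and $l<n$. By Lemma 2.2(b), we may apply Lemma 2.2(a) to $\operatorname{dist}(x,\mathbb R^l)^2+2(t-T_*)$. So $\mathcal N$ is empty after time $T_*$, which is again a contradiction. ∎

## 5. Barriers on flows with cylindrical singularities

### 5.1. Setting and main result

We need constants that are uniform over nearby flows. A **compact family** is a set $\mathcal F$ of flows, each starting from a closed submanifold, with the following two properties for some $T'>T$:

- All singular points with $t\le T'$ are cylindrical.
- Every sequence in $\mathcal F$ subconverges on $[0,T']$, and smoothly near $t=0$, to an element of $\mathcal F$.

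By Proposition 3.1(b), the single flow in Theorem 1.2 forms a compact family. From now on $\mathcal M\in\mathcal F$, all points have $0\le t\le T$, and constants may depend on $\mathcal F$.

Consider a sequence of regular points of flows in $\mathcal F$. It subconverges either to a regular point, where the convergence is smooth, or to a cylindrical point, where Proposition 3.1 applies. Arguing by contradiction, we obtain two uniform facts.

First, at scale $c\rho(X)$ about any regular point $X$, the flow is a single graph with scale-invariant bounds on all derivatives. Let $\bar d(x,t)=\operatorname{dist}(x,M_t)$, and let $\Pi$ be the nearest point projection onto the time-slices. Then $\bar d^2$ and $\Pi$ are smooth on $\{d<c\rho\}$, with scale-invariant bounds. Since the flow moves with speed at most $C/\rho$,
$$d\le\bar d\le d+Cd^2/\rho\qquad\text{on }\{d<c\rho\}.\tag{5.1}$$

Second, at regular points with sufficiently small $\rho$,
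$$|\mathbf H|\ge c/\rho,\qquad|\hat A|+|\nabla^\perp\nu|\le C\rho^{-1/4}.\tag{5.2}$$

**Proposition 5.1.**

*(a) There is a smooth function $S_0\ge0$ on the complement of the singular set in $\mathbb R^N\times[0,T]$ with $|D^j\partial_t^lS_0|\le C_{j,l}\,\rho^{-1-j-2l}$. It satisfies $\mathcal LS_0\ge0$ on the regular part of $\mathcal M$, and $S_0\ge1$ on $\{d<c\rho\}$.*

*(b) For each $E>1$ there are $K,C>0$ such that the following holds for the weight $\omega=e^{Kt}\rho^{-E}$. Let $X\in\mathcal M$ be regular and set $\hat\omega=\omega/\omega(X)$. Translate and rescale so that $X=0$ and $\rho(X)=1$. Then there are $L,\tau\in[C^{-1},C]$ and a smooth function $S$ on $\mathcal Z'=\bar B_{2L}\times[-\tau,0]$ such that:*

1. *$S(0)=1$, $\|S\|_{C^3}\le C$, and $S,\rho\ge C^{-1}$ on $\mathcal Z'$.*
2. *$\mathcal LS\ge C^{-1}$ on $\mathcal M\cap\mathcal Z'$.*
3. *$S\ge2\hat\omega$ on the parabolic boundary of $\mathcal Z=\bar B_L\times[-\tau,0]$.*

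*Points that precede the initial time are disregarded.*

### 5.2. Proof of Proposition 5.1

*(a)* The evolution equation of $\mathbf H$ gives
$$(\partial_t-\Delta)|\mathbf H|=\big(|A|^2-|\hat A|^2-|\nabla^\perp\nu|^2\big)|\mathbf H| .$$
So by (5.2), wherever $\rho$ is small enough,
$$\mathcal L(|\mathbf H|-1)=|A|^2-\big(|\hat A|^2+|\nabla^\perp\nu|^2\big)|\mathbf H|\ge c\rho^{-2}-C\rho^{-3/2}\ge0 .$$
Choose a smooth function $\psi\ge1$ with $\psi(h)=1$ for $h\le1$ and $\psi(h)=h-1$ for $h\ge3$. On the rest of $\mathcal M$, the function $\mathcal L\psi(|\mathbf H|)$ is bounded. So $S_0=e^{K_0t}\psi(|\mathbf H|)$ satisfies $\mathcal LS_0\ge0$ for large $K_0$, and it is comparable to $1/\rho$.

Extend $S_0$ as $(S_0\circ\Pi)\,\zeta\big(\Lambda\bar d^2(S_0\circ\Pi)^2\big)$. Here $\zeta$ is a cutoff function equal to $1$ near $0$, and $\Lambda$ is so large that the support lies in the region where $\Pi$ is smooth.

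*(b)* We first claim that there is a $\rho_0>0$ such that (b) holds with $K=0$ whenever $\rho(X)\le\rho_0$ before rescaling. Otherwise there are points $X_j$ with $\rho(X_j)\to0$ at which it fails for $C=j$. The rescaled flows subconverge to a model in which the origin is regular. So $T_*>0$, and $\rho\ge c$ on the model for $t\le0$.

On the model set $S=HG_R/(HG_R)(0)$ and $\tau=R^2$. Then $\mathcal LS>0$ by (4.4). By (2.1) and (4.3),
$$\frac{\rho^{-E}}S\le C\rho^{1-E}\frac R{|x|+R}.$$
By (4.1), we can choose first $R$ and then $L$ so large that this is at most $\frac14$ at all points of the model in the parabolic boundary of $\mathcal Z$. Extend $S$ to a smooth positive function on $\mathcal Z'$ that is large away from the model, so that $S>3\rho^{-E}$ on the whole parabolic boundary. By smooth convergence, $S$ has properties 1–3 at $X_j$ for large $j$, with a fixed constant. This proves the claim. Increasing $K$ only decreases $\hat\omega$ on $\mathcal Z$, so the claim holds for all $K\ge0$.

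If $\rho(X)\ge\rho_0$, take $L=\frac14$, $\Lambda=2^{E+6}$, $\tau=1/(4n\Lambda)$ and
$$S=e^{2t}\big(1+\Lambda(|x|^2+2nt)\big).$$
On $\mathcal Z'$ we have $\rho\ge\frac12$ and $|A|\le1$. So $\mathcal LS\ge S\ge\frac14$ and $\hat\omega\le2^Ee^{K\rho_0^2t}$. Property 3 holds on the lateral boundary by the choice of $\Lambda$, and on the bottom if $K$ is large. ∎

### 5.3. Touching a weak set flow

**Lemma 5.2.** *Suppose that $\bar d^2$ is smooth near a non-initial point $Z$ of a weak set flow $\mathcal N$, and that $|A|\le A_0$ at $\Pi(Z)$. Let $\phi>0$ be a smooth function on a convex region containing $Z$ and $\Pi(Z)$, with $\|\phi\|_{C^3}\le\varepsilon\le c(A_0)$. Suppose that $\bar d\le\phi$ on $\mathcal N$ in a backward neighborhood of $Z$, with equality at $Z$. Then*
$$\mathcal L\phi(\Pi(Z))\le C(A_0)\,\varepsilon^2 .$$

*Proof.* Let $\xi=D\bar d(Z)$, and let $\kappa_j$ be the eigenvalues of $\langle A,\xi\rangle$ at $\Pi(Z)$. Then $\partial_t(\bar d^2/2)=-\bar d\sum\kappa_j$. The Hessian of $\bar d^2/2$ is the identity on the normal space, and it has eigenvalues $-\bar d\kappa_j/(1-\bar d\kappa_j)$ on $TM$.

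For an $n$-plane $P$, let $\vartheta^2$ be the trace over $P$ of the normal projection. Then $|P\xi|\le\vartheta$, $|P-TM|\le C\vartheta$, and
$$\Box_P(\bar d^2/2)\le(1+C\bar d)|A|^2\bar d^2-(1-C\bar d)\vartheta^2 .$$
Apply the definition of a weak set flow to $(\bar d^2-\phi^2)/2$. We obtain a plane $P$ with $P\xi=PD\phi$ and
$$\phi\,\Box_P\phi\le(1+C\phi)|A|^2\phi^2-(1-C\phi)\vartheta^2+|PD\phi|^2 .$$
This shows first that $\vartheta\le C\varepsilon$. Now insert $|PD\phi|\le\vartheta$ and divide by $\phi$ to get $\Box_P\phi\le|A|^2\phi+C\varepsilon^2$. Replacing $P$ by $TM$, and $Z$ by $\Pi(Z)$, costs a further $C\varepsilon^2$. ∎

## 6. Proofs of the main results I

*Proof of Theorem 1.1.* Let $X_0=0$. Assertion (c) follows from Proposition 3.1(a) and (b). So that proposition applies at every singular point of a small compact neighborhood $\mathcal K=\mathcal M\cap\overline{\mathcal B(0,r_1)}$. By compactness, for each $\alpha<1$,
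$$\beta(X,s)\le C_\alpha s^\alpha\qquad\text{for }X\in\mathcal K,\ s\ge\rho(X).\tag{6.1}$$
In the same way, Proposition 3.1(d) gives the bound on $|\hat A|+|\nabla^\perp\nu|$. We will shrink $r_1$ finitely many times.

*Step 1: The optimal planes.* Let $X\in\mathcal K$ and let $s\ge\rho(X)$ be small. Then $\mathcal M_{X,s}$ is close to a model through the origin, and a model sweeps out an open subset of its plane near each of its points. By compactness, the spatial projection of $\mathcal M\cap\mathcal B(X,s)$ contains the vertices of an $(n+1)$-simplex of volume at least $cs^{n+1}$.

By (6.1), the optimal planes of two nested balls of this kind, with radii comparable to $s$, therefore make an angle of at most $Cs^{1/2}$. Summing over dyadic scales shows that the directions of $V(0,s)$ converge as $s\to0$. Rotate so that the limit is $\mathbb R^{n+1}$. The same summation gives
$$\angle\big(V(X,s),\mathbb R^{n+1}\big)\le C(s+\|X\|)^{1/2}.\tag{6.2}$$
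Consequently:

$(\ast)$ If $X_i\in\mathcal M$, $X_i\to0$ and $\rho(X_i)\le s_i\to0$, then $\mathcal M_{X_i,s_i}$ subconverges to a model in the fixed plane $\mathbb R^{n+1}$.

*Step 2: The flow is a graph.* Let $\pi(y,z,t)=y$. On a model in $\mathbb R^{n+1}$, this map is injective, and it is a local diffeomorphism at regular points. By $(\ast)$ with $s_i=\rho(X_i)$, it is a local diffeomorphism at regular points of $\mathcal K$.

We claim that $\pi$ is injective on $\mathcal K$ and that
$$\|X-X'\|\le C\big(|\pi X-\pi X'|+\rho(X)\big)\qquad\text{for }X,X'\in\mathcal K .\tag{6.3}$$
Given counterexamples $X_i,X_i'\to0$, apply $(\ast)$ with $s_i=\max\{\|X_i-X_i'\|,\rho(X_i)\}$. The two limit points have the same projection, so they coincide. Hence $\|X_i-X'_i\|=o(\rho(X_i))$. This is incompatible with a failure of (6.3). By smooth convergence near the origin, it is also incompatible with a failure of injectivity.

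So $\pi|_{\mathcal K}$ is a homeomorphism onto its image. Choose $\sigma$ such that the preimage of $B_{2\sigma}$ lies in $\mathcal B(0,r_1)$. Suppose that some $y_0\in B_\sigma$ is not in $\pi(\mathcal K)$, and let $\pi(X)$ be a nearest point of $\pi(\mathcal K)$. Then $X$ cannot be regular. Its tangent flow is therefore a cylinder whose projection lies in a half-space. But a shrinking cylinder sweeps out its whole $(n+1)$-plane, and by (6.2) this plane projects onto $\mathbb R^{n+1}$. This contradiction shows that, over $B=B_\sigma$, the set $\mathcal K$ is the graph of a continuous map $(f,u)$.

*Step 3: Regularity.* Let $X=(y,f(y),u(y))$ be regular and $\rho=\rho(X)$. By $(\ast)$, the map $(f,u)$ is smooth on $B_{c\rho}(y)$ with scale-invariant bounds. In particular, $c\rho\le|Du(y)|\le C\rho$ and $|D^2u(y)|\le C$.

If $X$ is singular, then (6.3) gives $|u(y')-u(y)|\le C|y'-y|^2$, so $Du(y)=0$. Thus $Du$ is continuous, and it has bounded derivative away from its zero set. Hence it is Lipschitz. At regular points, $\mathbf H$ is tangent to $\Sigma$, is normal to the level set, and satisfies $\langle\mathbf H,\nabla^\Sigma u\rangle=1$. This completes the proof of (b).

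By Campanato's criterion, it remains to approximate $f$ on each small ball $B_s(y)$ by an affine map, up to an error $C_\alpha s^{1+\alpha}$. If $s\ge c\rho$, then the graph over this ball lies in $\mathcal B(X,Cs)$ by (6.3), and (6.1) and (6.2) give the bound.

If $s\le c\rho$, write $V(X,\rho)$ as the graph of an affine map $\ell$. Then $z-\ell(y)$ solves the heat equation on $\mathcal M$ and is $O(\rho^{1+\alpha})$ on $\mathcal M\cap\mathcal B(X,\rho)$. Interior estimates give $|D^2f|\le C\rho^{\alpha-1}$ on $B_{c\rho}(y)$, and Taylor's theorem gives the bound. Shrinking $B$ finishes the proof. ∎

## 7. Proofs of the main results II

### 7.1. Stability and uniqueness

*Proof of Theorem 1.2.* We prove the estimate with a constant that is uniform over a compact family. By Lemma 2.2(b), $\mathcal N$ lies in a fixed bounded set, on which $\rho$ is bounded. So it suffices to consider small $\eta>0$.

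Take $\omega=e^{Kt}\rho^{-3}$ from Proposition 5.1(b). We claim that
$$d\le\eta S_0+C\eta^2\omega\qquad\text{on }\mathcal N\cap\{\rho>0\}.\tag{7.1}$$
This gives $d\rho\le C\eta$ where $\rho^2\ge\eta$. Where $\rho^2\le\eta$, that bound follows from $d\le\rho$.

The function $(d-\eta S_0)_+/\omega$ extends continuously by zero to the singular set. Let $\gamma(t)$ be its maximum on $\mathcal N$ up to time $t$. Then $\gamma(0)=0$, and $\gamma$ is continuous by Lemma 2.2(b).

Suppose that (7.1) fails. Then there are $\mathcal M_i$, $\mathcal N_i$ and $\eta_i\to0$ for which $\gamma(T)/\eta_i^2\to\infty$. Set $\gamma_i=\min\{\gamma(T),\eta_i\}$, and let $t_i$ be the first time at which $\gamma$ reaches this value. Then $\gamma_i\to0$, $\gamma_i/\eta_i^2\to\infty$, and
$$d\le\eta_iS_0+\gamma_i\omega\qquad\text{on }\mathcal N_i\cap\{t\le t_i\},\tag{7.2}$$
with equality at a point $Y_i$ at time $t_i$. Set
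$$r_i=\rho(Y_i)>0,\qquad a_i=\eta_i/r_i^2,\qquad\varepsilon_i=\gamma_i\,\omega(Y_i)/r_i .$$
Then $\varepsilon_i\le d(Y_i)/r_i\le1$, and
$$a_i^2/\varepsilon_i\le\eta_i^2/\gamma_i\to0 .\tag{7.3}$$
After passing to a subsequence, one of two cases occurs.

*Case 1: $\varepsilon_i\ge c>0$.* Then $r_i\to0$, so $Y_i$ subconverges to a cylindrical point of the limit flow. Rescale about $Y_i$ by $r_i^{-1}$. The flows subconverge to a limit with $\rho(0)=1$, which is a model by Proposition 3.1(a). The sets $\mathcal N_i\cap\{t\le t_i\}$ subconverge to a weak set flow $\mathcal N_\infty$ on $(-\infty,0]$ that contains the origin.

After rescaling, (7.2) gives $d\le Ca_i\rho^{-1}+\varepsilon_i\rho^{-3}$, and $d(0)\ge\varepsilon_i$. Since $a_i\to0$, we get $d\rho^3\le1$ on $\mathcal N_\infty$ and $d(0)>0$. This contradicts Proposition 4.1.

*Case 2: $\varepsilon_i\to0$.* Then $d(Y_i)/r_i\to0$. Let $X_i=\Pi(Y_i)$, and redefine $r_i,a_i,\varepsilon_i$ using $X_i$ in place of $Y_i$. This changes them by factors tending to $1$. Rescale about $X_i$ by $r_i^{-1}$, and take $S$ and $\mathcal Z$ from Proposition 5.1(b).

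The function $\hat S_0=r_iS_0$ is bounded in $C^3(\mathcal Z')$, and (7.2) becomes $d\le a_i\hat S_0+\varepsilon_i\hat\omega$. So by (5.1) and (7.3),
$$0\le\bar d-d\le C(a_i+\varepsilon_i)^2=o(\varepsilon_i)\qquad\text{on }\mathcal N_i\cap\mathcal Z .$$
Let $\lambda_i$ be the maximum of $(\bar d-a_i\hat S_0)/S$ on $\mathcal N_i\cap\mathcal Z$. This quotient is:

- at most $C\varepsilon_i$ everywhere;
- at least $(1-o(1))\varepsilon_i$ at $Y_i$;
- at most $(\frac12+o(1))\varepsilon_i$ on the parabolic boundary;
- at most $0$ at the initial time, if $\mathcal Z$ reaches it.

So the maximum is attained neither on the parabolic boundary nor at the initial time. Lemma 5.2 applies there to $\phi=a_i\hat S_0+\lambda_iS$. Since $\mathcal L\hat S_0\ge0$, it gives
$$c\,\varepsilon_i\le\lambda_i\mathcal LS\le\mathcal L\phi\le C(a_i+\varepsilon_i)^2=o(\varepsilon_i),$$
which is a contradiction. ∎

*Proof of Corollary 1.3.* (a) By Proposition 3.1(b), the hypothesis of Theorem 1.2 holds up to a time slightly later than $T$. Taking $\eta=0$, we see that up to that time $\mathcal M$ contains every weak set flow starting in $M_0$. This includes the level set flow, which in turn contains $\mathcal M$ by [AS].

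Let $\mathcal M'$ be another flow starting from $M_0$. Let $t^*$ be maximal such that the two flows agree on $[0,t^*)$, and suppose that $t^*\le T$. At time $t^*$ they have the same backward tangent flows. By unit-regularity, each point of $\mathcal M'$ at that time is regular or cylindrical.

So the previous paragraph applies to both flows, and their supports agree slightly beyond $t^*$. Their singular sets then agree too, since blow-ups of the support distinguish planes from cylinders. The singular set has dimension at most $n-1$ by [W1], so it carries no mass. On the regular part, both flows are given by $\mathcal H^n$. This contradicts the choice of $t^*$.

(b) By unit-regularity, the flows starting from $M_0^i$ are classical on a uniform time-interval. So every subsequential limit starts from $M_0$ and agrees with $\mathcal M$ by (a). Singular points can accumulate only at singular points of $\mathcal M$. After decreasing $T'$, the claim follows from Proposition 3.1(b). ∎

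### 7.2. Smooth dependence

The linearized operator on normal fields is
$$\mathcal JW=\nabla^\perp_tW-\Delta^\perp W-\textstyle\sum_{i,j}\langle W,A_{ij}\rangle A_{ij}.$$
Kato's inequality gives $\mathcal L|W|\le|\mathcal JW|$ where $W\ne0$.

**Lemma 7.1.** *For each $E>1$ there is a constant $\Lambda$, uniform over a compact family, with the following property. Let $\sigma>0$ and let $W$ be a smooth normal field on $\Omega=\mathcal M\cap\{\rho\ge\sigma,\ t\le T\}$. Suppose that $|\mathcal JW|\le\rho^{-E-2}$ on $\Omega$, and that $|W|\le\rho^{-E}$ wherever $t=0$ or $\rho\le\Lambda\sigma$. Then $|W|\le\Lambda\rho^{-E}$ on $\Omega$.*

*Proof.* Let $\gamma$ be the maximum of $|W|/\omega$, attained at $X$. We may assume that $\gamma>1$. Then $\rho(X)>\Lambda\sigma$. Take $S$ and $\mathcal Z$ at $X$ from Proposition 5.1(b). If $\Lambda$ is large, then $\mathcal M\cap\mathcal Z'\subset\Omega$.

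The maximum $\lambda$ of $|W|/S$ on $\mathcal M\cap\mathcal Z$ is at least $\gamma\omega(X)$. By property 3, it is not attained on the parabolic boundary. If it is attained at the initial time, then $\lambda\le C\rho(X)^{-E}$. Otherwise, at the maximum point and in the original units,
$$c\lambda\rho(X)^{-2}\le\mathcal L|W|\le C\rho(X)^{-E-2}.$$
In both cases $\gamma\le C$. ∎

*Proof of Theorem 1.4.* By Corollary 1.3, the flows $\mathcal M^s$ with $|s|\le s_0$ form a compact family if $s_0$ is small. We expand $\mathcal M^{s+h}$ about $\mathcal M^s$. All constants below are independent of $s$ and of small $h$. Let
$$\Omega_h=\mathcal M^s\cap\{\rho\ge|h|^{1/4},\ t\le T\}.$$

*Step 1: A graphical representation.* We claim that $\mathcal M^{s+h}$ is, over $\Omega_h$, the graph of a normal field $U$ whose scale-invariant $C^j$ norms tend to zero uniformly as $h\to0$. Consider $h_i\to0$ and points $X_i\in\Omega_{h_i}$. If $\rho(X_i)$ is bounded below, the claim at $X_i$ follows from smooth convergence.

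If $\rho(X_i)\to0$, rescale both flows by $\rho(X_i)^{-1}$ and apply Proposition 3.1(a). By Theorem 1.2, used in both directions and up to a time slightly later than $T$, the two supports are within distance $C|h_i|^{1/2}=o(\rho(X_i))$ of each other. So both sequences converge to the same model, smoothly near the origin. This proves the claim.

The field $U$ solves
$$\mathcal JU=\mathcal Q(U,\nabla U,\nabla^2U),\tag{7.4}$$
where $\mathcal Q$ is smooth, vanishes to second order at $0$, and obeys scale-invariant bounds.

*Step 2: Polynomial bounds.* Write $W=O_*(h^m)$ if $W$ and each of its spacetime derivatives are bounded on $\Omega_h$ by $C|h|^m\rho^{-E}$. Here $C$ and $E$ may depend on the derivative. On a collar $\{\rho\le\Lambda|h|^{1/4}\}$ we have $1\le\Lambda^{4m}|h|^m\rho^{-4m}$. So there a bound $O_*(1)$ implies a bound $O_*(h^m)$, with an exponent independent of $\Lambda$. Lemma 7.1 and Schauder estimates therefore give:

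$(\ast\ast)$ If $W=O_*(1)$, $\mathcal JW=O_*(h^m)$, and $W|_{t=0}=O(h^m)$ in every $C^j$, then $W=O_*(h^m)$.

*Step 3: The expansion.* We show by induction on $m$ that there are normal fields $V_j=O_*(1)$ on the regular part of $\mathcal M^s$, independent of $h$, such that
$$U=\sum_{j=1}^{m-1}h^jV_j+O_*(h^m).\tag{7.5}$$
Theorem 1.2 and (5.1) give $|U|\le C|h|/\rho$. Viewing (7.4) as a linear parabolic system for $U$, we obtain the case $m=1$ from Schauder estimates.

Assume (7.5). Since $\mathcal Q$ vanishes to second order, Taylor expansion gives
$$\mathcal JU=\sum_{j=1}^mh^jR_j+O_*(h^{m+1}),$$
with $R_j=O_*(1)$ independent of $h$. The initial data have an expansion $\sum_{j=1}^mh^jg_j+O(h^{m+1})$. Comparing coefficients shows that $\mathcal JV_j=R_j$ and $V_j|_{t=0}=g_j$ for $j<m$.

By (7.5), the fields $h^{-m}\big(U-\sum_{j<m}h^jV_j\big)$ converge locally smoothly along some sequence $h\to0$. Their limit $V_m$ is $O_*(1)$ and satisfies $\mathcal JV_m=R_m$ and $V_m|_{t=0}=g_m$. Applying $(\ast\ast)$, with $m+1$ in place of $m$, to $U-\sum_{j\le m}h^jV_j$ completes the induction.

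*Step 4: Conclusion.* Near a regular point of $\mathcal M^0$, write $\mathcal M^s$ as the graph of a function $\varphi_s(x,t)$ over a fixed plane. Here $\rho$ is bounded below. By (7.5), for all $m$ and $j$ the map $h\mapsto\varphi_{s+h}\in C^j$ agrees with a polynomial of degree less than $m$ up to $O(|h|^m)$, uniformly in $s$. By Campanato's criterion, $s\mapsto\varphi_s\in C^j$ is of class $C^{m-1}$. Since $m$ and $j$ are arbitrary, $\varphi$ is jointly smooth. ∎
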